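# Maximum Flow and Assignment in Strongly Polynomial Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic, strongly polynomial algorithm that computes a maximum flow in a directed graph with m arcs and arbitrary real capacities in m^{1+o(1)} time. The best previous bound was O(mn). More generally, minimum-cost flow can be solved in almost-linear time when either the capacities or the costs are arbitrary reals and the remaining data are polynomially bounded integers. The real-cost algorithm is Las Vegas and covers the assignment problem. When all data are real, we obtain expected time n·m^{1+o(1)}.

## 1. Results

Chen, Kyng, Liu, Peng, Probst Gutenberg and Sachdeva [1] solved minimum-cost flow with integer capacities up to U and integer costs up to C in time m^{1+o(1)} log U log C. The algorithm was derandomized in [2]; see also [3, 4, 5]. These bounds are weakly polynomial: they grow with the precision of the input. The best bounds that depend only on the graph have remained far from linear.

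| Problem with real data | Best previous bound | This paper |
|---|---|---|
| Maximum flow | O(mn), by King–Rao–Tarjan [6] and Orlin [7] | m^{1+o(1)} |
| Bipartite b-matching, maximum closure | O(mn) [7], or n^{ω+o(1)} [8] | m^{1+o(1)} |
| Assignment | O(mn + n² log n), by Fredman–Tarjan [9] | m^{1+o(1)} expected |
| Minimum-cost flow | O(m log n (m + n log n)), by Orlin [10] | n·m^{1+o(1)} expected |

For maximum flow there has been no polynomial improvement since the Õ(mn) algorithms of the early 1980s [8, 11]. Dadush, Orlin, Sidford and Végh [8] describe reaching O((mn)^{1−ε}), for any ε > 0, as a long-standing open problem. Almost-linear time with real data was recently achieved for shortest paths with negative weights [12].

**Theorem 1.** Minimum-cost flow with real capacities and demands, and integer costs of absolute value at most C, can be solved deterministically in time m^{1+o(1)} log(2C). In particular, maximum flow has a deterministic strongly polynomial m^{1+o(1)}-time algorithm.

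**Theorem 2.** Minimum-cost flow with real costs, and integer capacities and demands of absolute value at most U, has a Las Vegas algorithm with expected time m^{1+o(1)} log(2U).

**Theorem 3.** Minimum-cost flow with all data real has a Las Vegas algorithm with expected time n·m^{1+o(1)}.

Theorem 3 improves on [10] whenever m ≥ n^{1+ε}. We do not obtain almost-linear time when capacities and costs are both real.

**Model.** Real numbers are only added, subtracted, compared, and multiplied by dyadic rationals of polylogarithmic length, at unit cost. For rational inputs all numbers therefore have polynomial size. The computations of Sections 3 and 4 never touch the real input and use words of polylogarithmic length. We suppress the rounding of their lengths, gradients and step sizes. The inequalities have slack for it, and the linear constraints hold exactly because every step is a multiple of an integer vector. We assume that capacities are finite, that m ≥ n, and that m is large.

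**Idea.** We run an ℓ₁ interior point method in the style of [1], while adding the real right-hand side to the iterate at geometrically increasing rates. An arc whose value becomes large loses its sign constraint, as in the algorithms of Tardos [13] and Orlin [10] and the incremental algorithm of [3].

There can be Ω(m) scales, so we cannot spend linear time on each. The main observation is that adding the unknown optimal solution lowers a potential at a rate equal to that solution's weighted ℓ₁ length. At an approximately central point, any comparably short way of adding the same right-hand side lowers the potential almost as fast. Advancing through the scales thus pays for itself, and one potential of size O(m log m) covers all of them.

## 2. Tools

The *cycle space* of a digraph with arc set E consists of the circulations. The *cut space* consists of the tensions, that is, the vectors of potential differences. They are orthogonal complements. Throughout, W denotes either one, and ‖w‖_ℓ = Σ_e ℓ_e|w_e|.

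For F ⊆ E put W_F = W + ℝ^F. We use the following *completion property*:

> If y ∈ W_F vanishes on F, then some w ∈ W agrees with y off F and has ‖w‖_∞ ≤ ‖y‖₁.

To see this, decompose any w ∈ W that agrees with y off F into sign-consistent cycles or cuts, and discard those contained in F.

**Fact A** [1, 2]. Minimum-cost flow with polynomially bounded integer data can be solved deterministically in m^{1+o(1)} time, with integral optimal flow and potentials.

**Fact B (ratio oracle).** For cycles this is [3, Section 3]. For cuts it is [4, Definition 5.2 and Theorem 5.4].

Let the lengths ℓ > 0, their inverses, and the gradients g be polynomially bounded. Fix a threshold η ≤ 1. For some γ = m^{o(1)}, a deterministic data structure maintains a vector f ∈ W under the following operations.

- *Update* changes ℓ_e and g_e for one arc. *Read* returns f_e.
- *Find(q)* either selects Δ ∈ W with ‖Δ‖_ℓ ≤ 1 and g·Δ ≤ −q, or certifies that |g·w| ≤ γq‖w‖_ℓ for all w ∈ W.
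- *Move(α)* adds αΔ to f and reports some arcs.

Over any period in which e is neither updated nor reported, ℓ_e f_e changes by at most 2η. The total number of reports is at most 2Σα/η. After m^{1+o(1)} preprocessing, an operation takes amortized time γ/η, multiplied by 1+α for a move.

The cited structures may issue more reports than stated here. To obtain our form, run them with threshold η/4, and pass on a report only if ℓ_e f_e has changed by at least η/2 since e was last updated or passed on.

Both structures choose Δ from the lengths and gradients alone, and f is only bookkeeping. A logged sequence of operations can therefore be **replayed** on another copy with different step sizes, and the same vectors Δ are selected.

## 3. Routing a sparse vector

We first solve weighted ℓ₁ regression approximately, in time proportional to the support of the input. The use of stages follows Sherman's composition of approximate solvers [14].

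**Lemma 4 (router).** Let P = m^{O(1)}. There are Γ = m^{o(1)} and a deterministic data structure for changing lengths ℓ ∈ [1/P, P]^E with the following operation. Given a vector a with k nonzero entries and ‖a‖₁ ≤ P, in amortized time (k+1)m^{o(1)} it produces a number Λ and an implicit vector r ∈ a + W such that

‖r‖_ℓ ≤ Λ and 1 ≤ Λ ≤ Γ(1 + OPT), where OPT = min{‖v‖_ℓ : v ∈ a + W}.

Moreover r = r′ + r″, where ‖r″‖_ℓ ≤ Λ/P and r′ is the restriction to E of a sum Σα_sΔ_s with Σα_s ≤ Λ. The Δ_s are selected by a ratio oracle whose lengths on E are ℓ.

*Proof.* If a = 0, return r = 0 and Λ = 1.

Give every arc a twin, in parallel for the cycle space and in series for the cut space. Let π add each twin coordinate to its original. The corresponding space of the enlarged graph is π⁻¹(W), and we keep a ratio oracle for it. Let K be the set of twins of the support of a. Arcs of K get a common length λ, and all other twins get length P². Write ‖·‖ for the current weighted norm.

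Try the guesses B₀ = 1, 2, 4, … in turn. For each guess, start with y equal to a placed on K, with λ = 1/(2P), and with B = B₀. Then

π(y) ∈ a + W and ‖y‖ ≤ B/2. (1)

Let J = ⌈2^{√(log m · log γ)}⌉. A *stage* preserves (1) while multiplying λ by √J and B by 16γ.

For e ∈ K put σ_e = λ|y_e| + B/(2k), so that Σσ_e ≤ B. Start with t = 0 and S = 0, and define

Q = Σ_{e∈K} λ²(t y_e + S_e)² / (2σ_e).

The oracle's gradient g is supported on K. We reset g_e to ∂Q/∂S_e whenever t changes or e is reported. Let h = B/(24γk), and repeat the following J times:

> Increase t by 1. Then, while Find(1/γ) selects a vector Δ, add hΔ to S.

The oracle tracks S/h with threshold 1. So λS_e is within 3h of its value at the last reset, even in the middle of a step. Hence g_e differs from ∂Q/∂S_e by at most λ/(4γ), and each step lowers Q by at least h/(2γ).

Suppose B₀ ≥ 2·OPT, and let v be an optimal vector, placed on E. Then v − y ∈ π⁻¹(W) and ‖v − y‖ ≤ B. When a while loop ends, its certificate gives |g·y| = |g·(v − y)| ≤ B. The next increase of t therefore raises Q by at most

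B + B/8 + Σ_K λ²y_e²/(2σ_e) ≤ 2B.

The same bound holds for the first increase. So the stage makes at most 96γ²kJ steps and ends with Q ≤ 2BJ. We abandon the guess as soon as either bound fails.

If neither fails, replace y by y + S/J. By Cauchy–Schwarz, the norm of the new y on K is at most √(2QB)/J ≤ 2B/√J. Its norm off K is at most B/2 + 4γB. After multiplying λ by √J, the total is at most 8γB, so (1) is restored.

After R = O(log m / log J) stages we have λ ≥ P². Return r = π(y) and Λ = B, and let r″ be the contribution of the twins. The successful guess satisfies B₀ ≤ 1 + 4·OPT. Thus Γ = 4(16γ)^R = m^{o(1)} suffices. ∎

Replaying a call lets us add any multiple of its output to the vector of another oracle copy. It also lets us read any coordinate of r: compare a copy that has replayed the call with one that has not yet done so.

## 4. The interior point method

### 4.1 Statement

Let d ∈ ℝ^E. Let c ≥ 0 be an integer vector, and suppose we know an integer vector x° ∈ W with x° ≥ 1. Let M = m^{O(1)} be a power of two that is at least m, ‖c‖_∞ and ‖x°‖_∞. Consider the dual pair

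(P) min{c·x : x ∈ d + W, x ≥ 0},

(D) min{d·s : s ∈ c + W^⊥, s ≥ 0}.

Both are feasible, and a feasible pair is optimal exactly when s·x = 0. Fix an optimal vertex s* of (D). By total unimodularity it is integral, with entries at most M². Let x* be any optimal solution of (P).

The algorithm maintains a vector x and a growing set F of *free* arcs. A *representative* is a vector in d + W_F that vanishes on F.

The algorithm runs in phases. Phase j adds a vector d_j to x, modulo W. We set d₀ = 0 and θ₀ = ∞. Before each phase j ≥ 1, a *scheduler* looks at F. It either correctly declares that d ∈ W_F, which ends the run, or supplies a scale 0 < θ_j ≤ θ_{j−1}/2 and a vector d_j of polylogarithmic precision such that

‖d_j‖₁ ≤ M³⁰ and ‖d_j − d′/θ_j‖₁ ≤ M⁻¹⁴ for some representative d′. (2)

Put k_j = 1 + |supp d_j|.

**Proposition 5.** For any scheduler using at most M² phases, the phases can be executed deterministically in total time m^{o(1)}(m + Σk_j), with the following guarantees.

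(a) At all times s* vanishes on F, x > 0 off F, and s*·x ≤ M⁴. An arc e is freed only when x_e ≥ M⁶/2.

(b) During phase j we have x ∈ td + ε + W_F for some 0 ≤ t ≤ 2/θ_j and ‖ε‖₁ ≤ 1. During phase 0 we have x ∈ W.

(c) At the end of phase j, ‖x*_{E∖F}‖₁ ≤ M¹⁹‖d′‖₁ for every representative d′. Also ‖x*_{E∖F}‖₁ ≤ M²⁷θ_j.

Our schedulers always choose either θ_j = θ_{j−1}/2, or θ_j ≥ ‖d′‖_∞ for some representative d′. In both cases (c) gives

‖x*_{E∖F}‖₁ ≤ M²⁸θ_j at the start of phase j. (3)

### 4.2 The algorithm

Take P = M¹²⁰ in Lemma 4, and assume Γ ≥ log m. Define

- β = ⌈2^{√(log m · log Γ)}⌉, D* = ⌈log_β(m+1)⌉ and L = 66 log₂ M;
- p = (2L)^{−D*} and Z = 2(1+Γ)^{D*};
- κ = p/(8Z), q = κ/γ, η = q/(25(D*+1)) and ζ = qη.

All of these numbers and their inverses are at most m^{o(1)}.

The barrier is

φ(x) = ln(M⁶/x) + M⁻³/x.

Start with x = x°/M³ and F = ∅. A *main* ratio oracle holds the following lengths and gradients.

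- For e ∉ F: ℓ_e = −φ′(x̄_e) and g_e = c_e − ℓ_e, where x̄_e is the last recorded value of x_e.
- For e ∈ F: ℓ_e = M⁻⁵³ and g_e = c_e.

To *refresh* an arc e ∉ F, record x_e, free the arc if x_e ≥ M⁶/2, and update the main oracle. Reports about free arcs and twins are ignored.

There are D* routers. Each has two further oracle copies for replays, a *warning* copy and a *storage* copy. These copies and the main oracle have threshold η.

A phase consists of *ticks*. It has a clock that runs from 0 to 1, and it ends when the clock reaches 1. In phase j, let D be the least positive integer with β^D ≥ k_j. For each level i = 1, …, D, divide the ticks into consecutive *pieces* of β^{D−i} ticks.

For i < D, let H_i be the set of arcs refreshed since the start of the previous level-i piece. During the first piece, count from the start of the phase. Let H_D = ∅. Thus H₁ ⊇ H₂ ⊇ … ⊇ H_D. Put z₀ = d_j.

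A tick has four steps.

1. Refresh all arcs with outstanding reports.
2. For i = 1, …, D in order, if a level-i piece starts at this tick, *rebuild* level i:
   - Give router i the length M⁻⁵³ on H_i and the lengths ℓ elsewhere, updating only entries that change.
   - Let a₁ = d_j. For i > 1, let a_i be the restriction of z_{i−1} to H_{i−1}.
   - Route a_i, obtaining r_i and Λ_i. Put z_i = z_{i−1} − a_i + r_i.
   - If i < D, replay the call on the warning copy with multiplier τ_i = β^{D−i}ζ/Λ_i, and refresh the reported arcs.
3. Call Find(q) on the main oracle.
   - If it selects Δ, add ηΔ to x. This is a *centering tick*.
   - Otherwise let Λ = ΣΛ_i, and let δ be the smaller of ζ/Λ and the time left on the clock. Add δz_D to x and advance the clock by δ. This is an *advancing tick*.
4. For every piece that now ends, including at the end of the phase, replay its routing call on the storage copy. The multiplier is the clock time that elapsed during the piece.

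The vector x is implicit. We have z_D = d_j + Σ(r_i − a_i). The explicit terms d_j and a_i are accumulated when their phase or piece ends, and the completed terms r_i are held in the storage copies. Reading a coordinate of x or z_i therefore takes O(D*) oracle reads.

### 4.3 Proof of Proposition 5

The analysis uses the potential

Φ = s*·x + Σ_{e∉F} φ(x_e).

Initially s*·x = c·x ≤ 1, so Φ = O(m log m).

We prove all claims by simultaneous induction on the ticks. The hypotheses are that Φ ≤ M⁴, that 0 < x_e ≤ M⁶ off F, that s* vanishes on F, and that fewer than P ticks have occurred.

All terms of Φ are then nonnegative. Off F this gives x_e ≥ M⁻⁷ and M⁻⁶ ≤ ℓ_e ≤ M¹². When e is freed, s*_e M⁶/2 ≤ M⁴, so s*_e = 0 by integrality. Freeing an arc does not increase Φ. This gives (a).

Define ĝ = s* − ℓ off F and ĝ = 0 on F. Then ‖ĝ‖_∞ ≤ M¹², and ĝ·w = g·w for all w ∈ W.

**Step 1: the direction.** Every z_i lies in d_j + W. When a_i is formed,

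z_{i−1} − a_i = Σ_{h<i} r_h|_{E∖H_h}. (4)

This follows by induction on i. The set H_{i−1} is contained in every H_h with h < i, and it contains every arc added to those sets since a_{i−1} was formed.

Level D is rebuilt at every tick, so in step 3 we have z_D = Σ_i r_i|_{E∖H_i}. Off H_i, router i has the current lengths. Hence ‖z_D‖_ℓ ≤ Λ.

**Step 2: the recorded values stay accurate.** Fix e ∉ F. We bound the change of ℓ_e x_e since the last refresh of e.

- Centering ticks contribute at most 3η, including a step in progress.
- By Step 1, level i contributes only during pieces with e ∉ H_i. These pieces are consecutive in the history of router i, and they all use the length ℓ_e. The storage copy shows that the parts r′ of the completed pieces contribute at most 2η.
- For i < D, the current piece lasts at most τ_i clock time. The warning copy shows that its part r′ contributes at most 2η. For i = D the contribution is at most ζ.
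- All parts r″ together contribute at most ζ/P per tick, hence at most η in total.

The sum is at most 4(D*+1)η. Since ℓ_e x̄_e ≥ 1, this also bounds the relative change of x_e. So 0 < x_e ≤ M⁶ is preserved, and throughout every step

|φ′(x_e) + ℓ_e| ≤ qℓ_e/2. (5)

**Step 3: parts (b) and (c).** Modulo W, the vector x is the sum of the vectors d_j, each weighted by the clock time of its phase. So (2) gives (b), and t ≥ 1/θ_j at the end of phase j.

The last tick of a phase is advancing, and no refresh follows it within the phase. So at the end of a phase,

|ĝ·w| ≤ κ‖w‖_ℓ for all w ∈ W.

Let w be the completion of x*_{E∖F} − d′. Put X = Σ_{e∉F} ℓ_e x*_e, so that X ≥ M⁻⁶‖x*_{E∖F}‖₁. By complementary slackness, ĝ·w = −X − ĝ·d′. The completion property gives ‖w‖_ℓ ≤ 2X + 2M¹²‖d′‖₁. Therefore

X ≤ M¹²‖d′‖₁ + κ(2X + 2M¹²‖d′‖₁).

Since κ ≤ 1/8, we get X ≤ 2M¹²‖d′‖₁, which proves the first claim of (c). For the second, take d′ = (x − ε)_{E∖F}/t. Its ℓ₁ norm is at most M⁸θ_j.

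**Step 4: a comparison vector.** At the start of phase j ≥ 1, take d′ from (2). Let v be d_j plus the completion of (x*_{E∖F} − d′)/θ_j. In phase 0 let v = 0.

Then v ∈ d_j + W. Off F, it agrees with x*/θ_j up to ℓ₁ error M⁻¹⁴. Part (c) for the previous phase gives ‖v‖₁ ≤ M⁵².

At step 3 of each tick, define G = 1 + ‖v‖_ℓ. Then 1 ≤ G ≤ 2M⁶⁴. Since x* ≥ 0 and s*_e x*_e = 0 for every e,

ĝ·v ≤ 2 − G. (6)

Here the rounding error and the free arcs together account for less than 1.

**Step 5: many ticks have a short direction.** For a complete piece at a level i < D, let μ be the minimum of G over its ticks. Call the piece *good* if it has a predecessor in the phase and its μ is at least half that of its predecessor. Call a tick *good* if it lies in a good piece at every level i < D.

Consider a good tick, with its value G. For i < D, router i gave the minimum possible length to every arc refreshed during the preceding piece. So its lengths are at most the lengths ℓ at every tick of that piece. Measured in the lengths of router i, we therefore have 1 + ‖v‖ ≤ 2G. This also holds for i = D.

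The vector v − (z_{i−1} − a_i) lies in a_i + W. By (4) and Lemma 4,

Λ_i ≤ Γ(2G + Σ_{h<i} Λ_h).

It follows that

Λ ≤ ZG at every good tick. (7)

At an arbitrary tick, the same recursion with the bound 2M⁶⁴ in place of G gives Λ ≤ M⁶⁶. Hence ‖a_i‖₁ ≤ P, and the calls to Lemma 4 are legal.

The value μ cannot halve L − 1 times in a row. So any L consecutive complete pieces of one level include a good one. Apply this first to level 1, whose pieces have at most k_j ticks. Then apply it inside each good piece, where at least ⌊β/L⌋ ≥ β/(2L) of the subpieces are good. We conclude that at least p(N − Lk_j) of the first N ticks of phase j are good.

**Step 6: the potential falls.** By (5), a centering tick lowers Φ by at least qη/2 = ζ/2.

At an advancing tick, z_D − v ∈ W. The oracle's certificate and (6) give

ĝ·z_D ≤ 2 − G + κ(Λ + G).

By (5), the change in Φ is at most

δ(2 − G/2 + 2κΛ) ≤ 2δ + 2κζ − δG/2.

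If the tick is good and is not the last of its phase, then δ = ζ/Λ, and (7) gives δG/2 ≥ ζ/(2Z).

The values δ in a phase sum to at most 1. So the first N ticks of phase j change Φ by at most

2 + 2κζN − (ζ/(2Z))·(p(N − Lk_j) − 1) ≤ 4k_j − 2κζN. (8)

Thus Φ ≤ O(m log m) + 4Σk_j ≤ M⁴. Since Φ ≥ 0, the total number of ticks is m^{o(1)}(m + Σk_j), which is less than P. This closes the induction.

**Step 7: running time.** Let phase j have N_j ticks. The step sizes in the main oracle sum to at most ηN_j. In each warning or storage copy they sum to at most ζ(N_j + k_j). By Fact B there are O(D*)·Σ(N_j + k_j) refreshes in total.

Each refresh causes O(1) length updates per router. It contributes an entry to a_i in at most 2β rebuilds of each level i > 1. The rebuilds of level 1 in phase j have total input size at most k_j + βN_j. Lemma 4 now gives the stated running time. ∎

## 5. Real capacities: proof of Theorem 1

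Demands denote net inflows. Suppose first that the costs are polynomially bounded.

### 5.1 Reduction to (P)

Replace each arc e = (v,w) of capacity u_e by a new node of demand u_e. Give this node uncapacitated arcs from v and from w, with costs c_e and 0 respectively, and lower the demand of w by u_e. We call this the *bipartite transformation*.

The total flow in the new network is fixed, so we may add a constant to all costs to make c ≥ 1. Add a root with arcs to and from every node, each costing more than all non-root arcs together. An optimal flow uses root arcs only if the original instance is infeasible.

This is an instance of (P) in which W is the cycle space and d has net inflow equal to the demand vector b. Every arc lies on a directed cycle of length at most three through the root. The sum of these cycles serves as x°.

### 5.2 The scheduler

Maintain the connected components Y of F, with a heap of the values |b(Y)| for components that do not contain the root. For each such Y, put b(Y) on one arc from the root to Y. This defines a representative d′.

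If d′ = 0, stop. Otherwise let θ_j = min(θ_{j−1}/2, ‖d′‖_∞). Form d_j from d′/θ_j by discarding entries of absolute value below M⁻¹⁶ and rounding the others to multiples of M⁻¹⁶. Each rounding takes O(log m) comparisons. Since ‖d′‖₁ ≤ 2‖x*_{E∖F}‖₁, condition (2) follows from (3).

Every phase keeps at least one component. A kept component has an arc e ∉ F on its boundary with x*_e ≥ M⁻¹⁷θ_j. By (3), also x*_e ≤ M²⁸θ_j. A given arc can therefore be charged in only O(log m) phases, and at most twice in each.

Hence Σk_j = O(m log m), and the whole run takes m^{1+o(1)} time.

### 5.3 Recovering the exact flow

No arc is freed in phase 0, because there x_e ≤ c·x = s*·x ≤ M⁴. For an arc e of the final set F, let θ(e) be the scale of the phase in which it was freed.

**Lemma 6.** Some optimal flow X⁺ is supported on F and satisfies θ(e) ≤ X⁺_e ≤ M²⁸θ(e) for all e ∈ F.

*Proof.* Let E* = {e : s*_e = 0}, which contains F. By Gale's feasibility criterion, a flow on E* with demands b and lower bounds θ(e) on F exists under the following condition. For every node set S that no arc of E* leaves, b(S) must be at least the sum of θ(e) over the arcs of F entering S.

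If no arc of F enters S, the condition holds because x* is supported on E*.

Otherwise consider the moment when the first such arc e is freed. It has the largest θ(e) among them, and no earlier free arc crosses S. Arcs leaving S have s* ≥ 1, so by (a) they carry at most M⁴ in total. By (b),

t·b(S) + 1 ≥ M⁶/2 − M⁴, where t ≤ 2/θ(e).

Thus b(S) ≥ mθ(e), and the condition holds.

The resulting flow X⁺ is optimal by complementary slackness. The bounds (c) and (3) hold for every optimal solution. So (3) gives the upper bounds, and (c) with d′ = 0 shows that X⁺ vanishes off F. ∎

We now know each value of X⁺ up to a polynomial factor, and a scaling pass finishes the computation. Discard the arcs outside F and set X_e = θ(e). At scale σ, call an arc

- *old* if θ(e) > M³σ;
- *young* if θ(e) < M⁻³⁰σ;
- *current* otherwise.

For a node set Y, let ex(Y) be b(Y) minus the net inflow of X into Y. At the start of each round, three conditions hold:

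- X_e ≥ θ(e) for every arc;
- X_e = θ(e) for every young arc;
- Σ|ex(Y)| ≤ 10mσ, summed over the components Y of the old arcs.

**A round.** Contract the old arcs. Find integers ξ_e on the current arcs such that

- |ξ_e| ≤ 6m and X_e + σξ_e ≥ θ(e);
- after adding σξ to X, each component Y with deg Y > 0 incident current arcs has |ex(Y)| ≤ 2σ·deg Y.

Such integers exist. The restriction of X⁺ − X to the current arcs meets the imbalances up to total error σ, which is caused by the young arcs. Cancel its sign-consistent cycles, so that its entries are at most 6mσ. Then round toward zero to multiples of σ.

After division by σ and rounding of the bounds, these constraints form a flow feasibility problem with polynomially bounded integers. Its size is proportional to the number of current arcs, and Fact A solves it. Add σξ to X.

Components that meet no current arc have total imbalance at most σ. So now Σ|ex(Y)| ≤ 5mσ, and we may halve σ.

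**Skipping scales.** At the beginning, and whenever no arc is current, set σ = M³⁰·max θ(e), taking the maximum over arcs not yet processed. Only those arcs cause imbalance, so Lemma 6 gives the invariant. Each arc is current in O(log m) rounds, so the pass takes m^{1+o(1)} time.

**The final correction.** When all arcs are old, every component has zero imbalance. Route the remaining node imbalances along a maximum spanning forest T of F with weights θ(e).

The correction on e ∈ T is ±ex(S), where S is one side of e in its tree. Let σ be the last scale at which e was current. Since T is a maximum spanning forest, S was then a union of old components. So |ex(S)| ≤ 5mσ after that round. Later rounds change it by at most 6m²σ. The correction therefore has absolute value at most

11m²σ ≤ M³σ/2 < θ(e).

The final flow is nonnegative, meets the demands exactly, and is supported on F. By (a) it is optimal. Integral optimal potentials are shortest-path distances in its residual graph, which Fact A computes.

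### 5.4 Larger costs

We use a standard *capping* observation. Suppose all residual costs of a feasible flow are at least −K. Then residual costs above nK may be lowered to nK. Every simple cycle through a lowered arc still has positive cost, so no optimal residual circulation uses that arc. Optimal potentials for the capped problem remain optimal for the original one.

Now reveal the costs one bit at a time. After doubling the previous potentials, the previous optimal flow has residual reduced costs at least −1. So each bit requires one instance with costs bounded by n.

Maximum flow is the case of one return arc of cost −1, with all other costs zero. ∎

## 6. Real costs: proof of Theorem 2

### 6.1 Reduction to (D)

Find an integral feasible flow by [2], and apply capacity scaling [15] to the residual circulation problem. Revealing one more bit of the capacities changes some optimal solution by at most m on each arc. So O(log 2U) instances with capacities at most m suffice.

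Apply the bipartite transformation to such an instance, without a root. Let W be the **cut space**, let d be the real cost vector, and let c be an integral feasible flow. Every arc goes from an original node to a new node, so the all-ones vector is a tension and serves as x°.

The flow problem is now (D). Once d ∈ W_F, the objective d·s is constant on the feasible flows that vanish on F. These include s*, so all of them are optimal, and Fact A finds one.

It remains to build a scheduler. Call the arcs outside F *live*. A representative is a cost vector on the live arcs that differs from d by a tension. We need representatives with few large entries.

### 6.2 A random spanning forest

Put ν = ⌈2^{(log m)^{2/3}}⌉.

**Lemma 7.** There is χ = 2^{O((log m)^{1/3} log log m)} with the following property. Given a multigraph with k ≤ m arcs, we can sample a maximal spanning forest T in time k·m^{o(1)}. For every fixed arc set B, the expected number of non-tree arcs whose fundamental cycle meets B is at most χ|B| + k/(4ν).

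*Proof.* Treat connected components separately, and let ρ = ν². For an arc e of a rooted spanning forest R, let load(e) be the number of arcs with exactly one end in the subtree below e. Put load(e) = 0 for e ∉ R.

Suppose k > ρ³. For any lengths ℓ, apply [1, Lemma 6.5] with parameter ρ³ and weights equal to the lengths. In Õ(k) time it gives a forest with O(k/ρ³) trees such that

Σℓ_e·load(e) ≤ AΣℓ_e and max load ≤ w,

where A = polylog m and w = Õ(ρ³). The first bound is that lemma's total stretch bound. The second follows from its volume bound on the pieces. If k ≤ ρ³, a low-stretch spanning tree [1, Theorem 3.2] gives the same two bounds with a single tree.

Following Räcke [16] and Mądry [17], run ⌈w ln m⌉ rounds with ℓ_e = exp(previous total load of e / w). Each round multiplies Σℓ_e by at most 1 + 2A/w. So a uniformly chosen forest R from these rounds has expected load at most 1 + 2A on every arc.

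If k ≤ ρ³, output R. Otherwise contract R, keep each remaining arc independently with probability 1/ρ, and recursively obtain a forest T′ of the sample. Output any spanning tree containing R ∪ T′. If the sample has more than 2k/ρ arcs, which has probability at most 1/m, finish arbitrarily instead. The recursion depth is O((log m)^{1/3}).

Let cut(T,B) count the arcs whose ends lie in different components of T∖B. We bound its expectation by a|B| + εk, by induction on the depth. In the base case a = 1 + 2A and ε = 0.

Let B′ consist of B and all arcs counted in load(e) for some e ∈ B. Its expected size is at most (2+2A)|B|. If an arc outside B′ has both ends in one tree of R, its tree path avoids B. If it joins two trees, the paths from its ends to their roots avoid B. So an arc outside B′ is counted in cut(T,B) only if it crosses the partition of the contracted graph into components of T′∖B′.

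The contracted graph has N = O(k/ρ³) nodes, and hence at most m^N partitions. Apply a Chernoff bound and a union bound. With probability at least 1 − 1/m, every partition is crossed by at most 2ρ times its number of sampled crossing arcs, plus O(ρN log m).

Taking expectations, one level of recursion replaces (a, ε) by

((2+2A)(1+2a), 2ε + 1/ρ).

At the top, ε ≤ 1/(4ν). The number of arcs in the lemma is at most |B| + cut(T,B), so χ = a + 1 suffices. ∎

### 6.3 The scheduler

Maintain an explicit representative d′ and a stack of pairs (K_i, ε_i), with (K₀, ε₀) = (E, 0). The sets are nested, and |K_i| ≤ m_i := m/ν^i. Every live arc outside K_i has |d′_e| ≤ ε_i.

Assume d ≠ 0. Before phase j, do the following.

1. Set θ_j = θ_{j−1}/2, or θ₁ = ‖d‖_∞ for the first phase. If the top pair is (∅, ε), stop when ε = 0, and otherwise replace θ_j by min(θ_j, ε).
2. Pop pairs until the top pair (K_i, ε_i) has ε_i ≤ M⁻¹⁶θ_j. We say that the phase *belongs* to this pair.
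3. In the live graph, contract the arcs outside K_i. Sample T in this minor by Lemma 7. Add to d′ a tension of the minor that makes it vanish on T. Only entries in K_i change.
4. Output the restriction of d′/θ_j to K_i, rounded to multiples of M⁻¹⁶.
5. Let K_{i+1} consist of the ⌊m_{i+1}⌋ live arcs of K_i with largest |d′_e|, or all of them if there are fewer. Let ε_{i+1} be the maximum of ε_i and the values |d′_e| on the other live arcs of K_i. Push this pair.

For each depth i, keep a dynamic connectivity structure [18] on the live arcs outside K_i. Replacing K_i costs O(m_i) updates, and freeing an arc costs one update per depth. Preparing a phase at depth i then takes m_i·m^{o(1)} time.

After step 3, each nonzero entry in K_i is the signed sum of d′ around a fundamental cycle of the minor. Lift this cycle to the live graph, on which d′ − x* is a tension. The entry then has absolute value at most ‖x*_{E∖F}‖₁ + mε_i. Together with (3), this proves (2).

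**Lemma 8.** Conditioned on the history before a pair is pushed, the expected number of phases belonging to it is O(νχ log² m).

*Proof.* Let the pair be (K, ε), at depth i. Consider the components of the live graph with K removed. The *size* of a component is the number of ends of arcs of K that it contains, whether or not those arcs are live. Define

Ψ = (number of live arcs in K) + Σ log₂(size of the component containing the end),

where the sum runs over all ends of arcs of K. Then 0 ≤ Ψ = O(m_i log m), and deleting arcs never increases Ψ.

Fix a phase belonging to the pair, just before T is sampled. Put b₀ = m_i/(4νχ). Let τ be the least number at least ε such that deleting all live arcs with x*_e > τ would lower Ψ by at most b₀.

That deletion would split each component into parts. Call a part of largest size the *main* part. Let B consist of the live arcs of K that would be deleted or would have an end outside the main parts. Each such arc lowers Ψ by at least 1, so |B| ≤ b₀.

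A cycle of the minor that avoids B lifts, through the main parts, to a live cycle on which x* ≤ τ. Its signed d′-sum in the minor therefore has absolute value at most m(τ + ε) ≤ 2Mτ.

By Lemma 7 and Markov's inequality, with probability at least 1/2 at most m_i/ν fundamental cycles meet B. Call the phase a *success* in this case. After a success, ε_{i+1} ≤ 2Mτ. The next phase belonging to our pair, if there is one, therefore has scale below 2M¹⁷τ. After O(log m) more of its phases, the scale is below M⁻²⁸τ.

- If τ = ε, step 2 prevents the pair from having that many more phases.
- If τ > ε, then by (3) every arc with x*_e ≥ τ is free by that time. By the minimality of τ, the value Ψ has fallen by more than b₀.

The second case occurs in at most O(νχ log m) disjoint periods. The expected wait for a success is at most two phases. ∎

Each phase pushes one pair. So the expected number of phases at depth i is at most O(νχ log² m)^{i+1}. Phases occur only at depths i ≤ (log m)^{1/3}. The expected value of Σk_j and the scheduler's expected time are therefore both at most

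m^{o(1)} · Σ_i (m/ν^i) · O(νχ log² m)^{i+1} = m^{1+o(1)}.

Restart if the run reaches M² phases, which has probability o(1). Proposition 5 now proves Theorem 2. ∎

## 7. All data real: proof of Theorem 3

Remove loops, and check feasibility using Theorem 1. For the analysis, fix the reduced costs c* of an optimal dual solution.

We repeatedly fix arcs at values that they take in every optimal flow, and remove them. One iteration on the remaining graph has four steps.

1. Sample a maximal spanning forest T within total variation distance 1/10 of uniform. This takes Õ(m) time [19]. Replace c by the reduced costs that vanish on T.
2. Find the least θ ∈ {0} ∪ {|c_e|} for which some feasible flow has all residual costs at least −θ. A candidate θ fixes the arcs with |c_e| > θ at their bounds, so binary search takes O(log m) maximum flow computations. If θ = 0, the flow is optimal and we stop.
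3. Let ε = θ/(4n³), and round the costs to the nearest multiples of ε. By capping (Section 5.4), the rounded problem has polynomially bounded integer costs in units of ε. Theorem 1 gives a flow f and potentials under which every residual arc of f has true reduced cost at least −ε.
4. Let R be the graph of residual arcs of f with reduced cost at most nε. Fix at f_e every arc e that has no residual copy on a directed cycle of R.

**Step 4 is valid.** For any optimal flow f*, the difference f* − f decomposes into simple residual cycles of nonpositive cost. All of these cycles lie in R.

**Every arc with |c*_e| ≥ θ/n is fixed.** A residual arc of f with c* < 0 is saturated by f*, so it lies on one of those cycles. All arcs of that cycle have c* ≤ 0, and the cycle costs at least −nε. So every residual arc of f has c* ≥ −nε.

An arc that is not fixed lies on a residual cycle of cost at most n²ε. It therefore has |c*_e| ≤ 2n²ε < θ/n.

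**The forest T contains such an arc.** The vector c − c* is a tension that equals −c* on T. If |c*| < θ/n throughout T, then |c − c*| < θ on every arc. An optimal flow would then have all residual costs greater than −θ, contradicting the choice of θ.

**Counting iterations.** Order the remaining arcs by decreasing |c*_e|. Let j be least such that at most half of the maximal spanning forests avoid the first j arcs. With probability at least 1/3, the forest T avoids the first j − 1 arcs. In that case all of the first j arcs are fixed.

Removing those arcs either increases the number of components or at least halves the number of maximal spanning forests. The latter number starts at most m^n, and deleting arcs never increases it. So the expected number of iterations is O(n log m). Each takes m^{1+o(1)} time. ∎
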